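\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sphere packing and linear programming in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Cohn--Elkies linear programming bound is strictly larger than the sphere packing density in every dimension $D\geq 5$ except 8 and 24. Combined with known results, this shows that the bound is sharp precisely in dimensions 1, 2, 8, and 24. The proof deduces from sharpness that some optimal packing is periodic, and then that it is an even unimodular lattice.
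\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Linear programming turns an auxiliary function on $\R^D$ into an upper bound for the density of sphere packings. The best such bound, which we call the LP bound, is \emph{sharp} if it equals the optimal density. This happens in dimension 1 \cite{CE}, in dimensions 8 and 24 \cite{V,CKMRV}, and, by a recent preprint \cite{O2}, in dimension 2. It has been conjectured that there are no other cases \cite{CdLS,L,CDV}. So far, sharpness has been excluded one dimension at a time, by computing a lower bound for the LP bound that exceeds the three-point packing bound of Cohn, de Laat, and Salmon \cite{CdLS}. De Courcy-Ireland, Dostert, and Viazovska \cite{CDV} did this in dimension 6, and Table~\ref{table:status} lists the eight dimensions that have been settled in this way. In this article, we prove the conjecture.

\begin{theorem} \label{thm:main}
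If $D\geq 5$ and $D \neq 8, 24$, then the LP bound in dimension $D$ is strictly larger than the sphere packing density.
\end{theorem}

Adding Li's results for $D=3,4$ \cite{L} and the four sharp cases gives the complete answer.

\begin{corollary} \label{cor:main}
The LP bound is sharp if and only if $D \in \{1,2,8,24\}$.
\end{corollary}

The proof of Theorem~\ref{thm:main} needs no computer. On the other hand, it argues by contradiction and gives no numerical value for the difference between the two quantities, as the computations in Table~\ref{table:status} do.

\begin{table}[h]
\begin{tabular}{lll}
\toprule
$D$ & LP bound & Source \\ \midrule
1, 2, 8, 24 & sharp & \cite{CE}, \cite{O2}, \cite{V}, \cite{CKMRV} \\
3, 4, 5 & not sharp & \cite{L} with \cite{CdLS} \\
6 & not sharp & \cite{CDV} with \cite{CdLS} \\
10, 11 & not sharp & \cite{Epi} with \cite{CdLS} \\
12, 16 & not sharp & \cite{CT} with \cite{CdLS} \\
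all others & not sharp & Theorem~\ref{thm:main} \\ \bottomrule
\end{tabular}
\medskip
\caption{Sharpness by dimension. Theorem~\ref{thm:main} also gives new proofs for $D=5,6,10,11,12,16$.}
\label{table:status}
\end{table}

To describe the proof, we recall the bound. Write $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$, let $B(p,R)$ be the closed ball with center $p$ and radius $R$, and put $B_R=B(0,R)$. A continuous, integrable $f:\R^D\to\R$ is \emph{admissible} with radius $r$ if $f(x)\leq0$ for $|x|\geq r$, $\widehat f\geq0$, and $\widehat f(0)>0$.

\begin{theorem}[Cohn--Elkies \cite{CE}] \label{thm:ce}
If $f$ is admissible with radius $r$, then every sphere packing in $\R^D$ has density at most $\vol(B_{r/2})f(0)/\widehat f(0)$.
\end{theorem}

The LP bound is the infimum over all admissible $f$. Restricting to a smaller class, such as Schwartz functions, cannot lower it, so Theorem~\ref{thm:main} covers those variants as well. The infimum is attained by a radial $f$, which we scale so that $f(0)=\widehat f(0)=1$. Call a set $X\subset\R^D$ \emph{tight} if its points are at least $r$ apart and
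\begin{equation} \label{eqn:tight}
f(x-y)=0\ \text{ for distinct } x,y\in X,\qquad \sum_{x\in X}f(z-x)=1\ \text{ for almost every } z .
\end{equation}
These are the conditions for equality in Theorem~\ref{thm:ce}. Theorem~\ref{thm:main} follows from three propositions, in which $D\geq5$.

\begin{proposition} \label{prop:periodic}
If the LP bound is sharp, then tight sets exist. Every tight set is periodic. After translation and scaling, it lies in $\Q P$, where $P$ is a lattice of periods with a rational Gram matrix.
\end{proposition}

\begin{proposition} \label{prop:unimodular}
Every tight set is a translate of an even unimodular lattice.
\end{proposition}

\begin{proposition} \label{prop:824}
If an even unimodular lattice is tight, then $D=8$ or $24$.
\end{proposition}

For the first, we show that the contact graph of a tight set is so rigid that two tight sets which are close on a ball are exponentially close, up to an isometry, in its interior. The second condition in (\ref{eqn:tight}) forbids two different tight sets to be exponentially close in a half-space, and the two facts together force periodicity. For the second proposition, a periodic tight set imposes double zeros on $f$ and $\widehat f$. A $p$-adic argument shows that these are always at least as dense as the zeros in dimensions 8 and 24, and that only even unimodular lattices avoid producing more. A uniqueness theorem shows that $f$ cannot have more. The third proposition is proved with modular forms.

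There are other results on the limits of the method. Dual bounds exceed the best \emph{known} packings in dimensions 7, 9, 13, 20, 28, 32, and 36 \cite{L,CT,Epi,J}, which left open that a denser packing might match the LP bound. The exponential rate of the LP bound as $D\to\infty$ was determined in \cite[Chapter 1]{O1}.

We borrow several ideas. Attainment of the optimum goes back to \cite{CG} for the related sign uncertainty problem, and appears in \cite{S} for packing programs. The passage from a spectral gap to periodicity through half-spaces is known for sequences and fields with finitely many or discrete values \cite{IK,BSW,LR}; compare \cite{BL}. Our rigidity estimate, which replaces that discreteness, uses the compactness method of \cite{AL}. Section~\ref{sec:zeros} follows the strategy of Kulikov, Nazarov, and Sodin \cite{KNS}, who treat simple zeros on the line with supercritical spacing. Lemma~\ref{lem:mellin} is an explicit form of the Mellin transform argument of \cite[Chapter 1]{O1}. Summation formulas of the kind in Lemma~\ref{lem:derivative} are related to \cite{CKMRV2,HMR}.

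In Section~\ref{sec:tight}, we construct tight sets and study their contacts. In Section~\ref{sec:periodic}, we prove Proposition~\ref{prop:periodic}. Sections~\ref{sec:distances} and \ref{sec:zeros} give the arithmetic and analytic halves of Proposition~\ref{prop:unimodular}, and Section~\ref{sec:modular} proves Proposition~\ref{prop:824}. Throughout, $D\geq5$, and $C,c$ are positive constants that may depend on $D$ and $f$. A \emph{gap} of a discrete subset of $\R$ is the distance between two consecutive points.

\section{Tight packings} \label{sec:tight}

In this section, we draw the first consequences of equality in Theorem~\ref{thm:ce}.

\begin{lemma} \label{lem:optimal}
The LP bound is attained by a radial $f$, and $\int|x|^2|f|<\infty$.
\end{lemma}

\begin{proof}
Take radial admissible $f_n$ with radius 1 and $f_n(0)=1$, such that $\widehat f_n(0)$ tends to its supremum $s$. Since $|f_n|\leq1$, $\int f_n>0$, and $f_n\leq0$ outside $B_1$, the sequence is bounded in $L^1$ and $L^2$. A weak $L^2$ limit $f$ is integrable and obeys the sign conditions. It has $\int\widehat f\leq1$, so it is continuous with $f(0)\leq1$. For $R\geq1$ we have $\int_{B_R}f=\lim\int_{B_R}f_n\geq s$. Hence $\widehat f(0)\geq s$ and $f$ is optimal.

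The function $fe^{-\varepsilon|x|^2}$ is also admissible, so $\int f\cdot(1-e^{-\varepsilon|x|^2})\geq0$ by optimality. The integral over $B_1$ is $O(\varepsilon)$, and the rest of the integrand is nonpositive. Divide by $\varepsilon$ and apply Fatou's lemma.
\end{proof}

We fix this $f$, scaled so that $f(0)=\widehat f(0)=1$, and let $r$ be its radius. Write $f(x)=F(|x|^2)$ and $\widehat f(\xi)=G(|\xi|^2)$. The standard estimates for Bessel functions give
\begin{equation} \label{eqn:bessel}
f(x)=\int\widehat f(\xi)J(|x||\xi|)\,d\xi,\qquad |J^{(j)}(t)|\leq C_j(1+t)^{-(D-1)/2},
\end{equation}
where $J(|x|)$ is the transform of the uniform probability measure on the unit sphere. The same holds with $f$ and $\widehat f$ exchanged. As $D\geq5$, both $F$ and $G$ are $C^2$ on $(0,\infty)$.

Write $\delta_X=\sum_{x\in X}\delta_x$. If $X$ is periodic under a lattice $P$, let $\phi(v)$ be the number of points of $X\cap(X-v)$ per unit volume. For $\xi\in P^*$, let $\psi(\xi)$ be the squared modulus of the Fourier coefficient of $\delta_X$, and put $\psi=0$ elsewhere. If $X$ is also tight, then (\ref{eqn:tight}) says that
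\begin{equation} \label{eqn:slack}
f(v)\phi(v)=0\ \text{ for } v\neq0,\qquad \widehat f(\xi)\psi(\xi)=0\ \text{ for }\xi\neq0 .
\end{equation}
Let $\Omega$ be the space of all tight sets, with the topology of vague convergence of $\delta_X$. It is invariant under isometries.

\begin{lemma} \label{lem:exist}
The space $\Omega$ is compact, and it is nonempty if the LP bound is sharp. If $X_n\in\Omega$ and $R_n\to\infty$, then $m_n=R_n^{-D}\sum_{x\in X_n}\delta_{x/R_n}$ converges vaguely to Lebesgue measure.
\end{lemma}

\begin{proof}
The $r$-separated sets form a compact space. On it, $\sum_{x \in X}(f*\chi)(x)$ converges uniformly for each $\chi\in C_c(\R^D)$, so (\ref{eqn:tight}) is a closed condition. For the last claim, integrate $f*\delta_X=1$ against $\chi(\cdot/R)$ with $\chi\in C_c^\infty$. Replacing $f$ by $\delta_0$ costs $O(R^D\int|f(y)|\min(1,|y|/R)\,dy)=o(R^D)$.

If the bound is sharp, there are periodic $r$-separated sets with $\rho\to1$ points per unit volume. Poisson summation gives $\sum\widehat f\psi\leq\sum f\phi$: apply it to the convolution of $f$ with a compactly supported, nonnegative, positive definite approximate identity, and use Fatou's lemma on both sides. Thus
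\[
\sum_{v\neq0}|f(v)|\phi(v)+\sum_{\xi\neq0}\widehat f(\xi)\psi(\xi)\leq\rho-\rho^2\to0 .
\]
The mean square of $f*\delta_X-\rho$ is $\sum_{\xi\neq0}\widehat f(\xi)^2\psi(\xi)$, which also tends to 0. For a uniformly random translate of $X$ and fixed $R$, the expected values of $\int_{B_R}|f*\delta_X-1|^2$ and $\sum_{x\in X\cap B_R}\sum_{y\neq x}|f(x-y)|$ therefore tend to 0. Choose translates for which these quantities tend to 0 for every $R$. Any limit point is tight.
\end{proof}

From now on we assume that $\Omega$ is nonempty. For points of a tight set, write $x\sim y$ if $|x-y|=r$. Sums over $x\sim y$ run over ordered pairs.

\begin{lemma} \label{lem:contact}
We have $F(r^2)=0$, $F'(r^2)<0$, and $\int|\xi|^2\widehat f<\infty$. Every point $x$ of a tight set has a neighbor, and
\begin{equation} \label{eqn:balance}
\sum_{y\sim x}(y-x)=0 .
\end{equation}
There is $\varepsilon_0>0$ such that no distance in a tight set lies in $(r,r+\varepsilon_0]$.
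\end{lemma}

\begin{proof}
Take $x=0$. For small $z$, the terms $f(z-y)$ with $|y|>r$ are nonpositive. So (\ref{eqn:tight}) and continuity give
\[
c|z|^2\leq\int(1-\cos2\pi\langle z,\xi\rangle)\widehat f(\xi)\,d\xi=1-f(z)\leq\sum_{y\sim0}f(z-y).
\]
Hence there is a neighbor, and $F(r^2)=0$. The right side is $C^2$ near $z=0$, where it attains its minimum 0. It is therefore $O(|z|^2)$, which gives the second moment of $\widehat f$. Its gradient at 0 vanishes, so $F'(r^2)\sum_{y\sim0}y=0$. If $F'(r^2)=0$, then the sign condition gives $F''(r^2)\leq0$, and the right side is at most $o(|z|^2)$, which is false. So $F'(r^2)<0$, and $r^2$ is an isolated zero of $F$.
\end{proof}

The next lemma says that the contacts are, on average, eutactic and perfect in the sense of Voronoi.

\begin{lemma} \label{lem:perfect}
Let $X_n\in\Omega$ and $R_n\to\infty$. Along a subsequence, the measures $R_n^{-D}\sum_{x\sim y}\delta_{(x/R_n,\,y-x)}$ converge vaguely to $dp\,d\sigma_p(u)$, where the $\sigma_p$ are measures of bounded mass on $\{|u|=r\}$. For almost every $p$:
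\begin{enumerate}
\item[(a)] $\int u\otimes u\,d\sigma_p(u)=-I/(2F'(r^2))$;
\item[(b)] if $M$ is symmetric and $\langle Mu,u\rangle=0$ for $\sigma_p$-almost every $u$, then $M=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit has this form because the number of neighbors is bounded. For $0\leq\eta\in C_c^\infty$ and a matrix $A$ near $I$,
\[
R_n^{-D}\sum_{x,y\in X_n}\eta(x/R_n)\eta(y/R_n)f(A(x-y))=\int\widehat{f\circ A}(\xi/R_n)\,|\widehat{\eta m_n}(\xi)|^2d\xi .
\]
By Fatou's lemma, the right side is at least $\int\eta^2/\det A-o(1)$. On the left, pairs with $|x-y|>r+\varepsilon_0$ contribute nonpositive terms. It follows that, for almost every $p$ and all $A$ near $I$,
\[
\int f(Au)\,d\sigma_p(u)\geq\frac1{\det A}-1 .
\]
Equality holds at $A=I$, and differentiating there gives (a). In (b), we have $\tr M=0$ by (a). For $A=I+tM$, the left side is nonpositive because $|Au|\geq r$. The right side is $\frac12t^2\tr M^2+O(t^3)$, so $M=0$.
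\end{proof}

With $X_n$ and $R_n$ as above, we identify a function $h$ on $X_n$ with the corresponding function on $X_n/R_n$, and set
\[
\|h\|_n^2=\int|h|^2dm_n,\qquad \mathcal E_n(h)=R_n^{2-D}\sum_{x\sim y}|h(x)-h(y)|^2 .
\]

\begin{lemma} \label{lem:compact}
Suppose the $h_n$ are supported in a fixed ball of the rescaled space, $\|h_n\|_n$ and $\mathcal E_n(h_n)$ are bounded, and $h_nm_n\to h\,dp$ vaguely. Then $\|h_n-\chi\|_n\to\|h-\chi\|_{L^2}$ for every $\chi\in C_c(\R^D)$.
\end{lemma}

\begin{proof}
Let $g$ be a finitely supported real function on a tight set, with $\widehat g(\xi)=\sum g(x)e^{-2\pi i\langle x,\xi\rangle}$. By (\ref{eqn:tight}), $\int\widehat f|\widehat g|^2=\sum g(x)^2$, and for almost every $a$,
\[
\int(1-\cos2\pi\langle a,\xi\rangle)\widehat f|\widehat g|^2d\xi=\frac12\sum_{x,y}(g(x)-g(y))^2f(x-y+a).
\]
If $|a|\leq\varepsilon_0$, only neighbors contribute positive terms on the right. Averaging over such $a$ gives $\int\min(1,|\xi|^2)\widehat f|\widehat g|^2\leq C\sum_{x\sim y}(g(x)-g(y))^2$.

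After rescaling, $\|h_n\|_n^2=\int\widehat f(\xi/R_n)|\widehat{h_nm_n}(\xi)|^2d\xi$, and the region $|\xi|>K$ contributes at most $C\mathcal E_n(h_n)/K^2$ when $R_n\geq K$. On $|\xi|\leq K$ the integrand converges boundedly to $|\widehat h|^2$. Thus $\|h_n\|_n\to\|h\|_{L^2}$, and the claim follows by expanding the square.
\end{proof}

\section{Periodicity} \label{sec:periodic}

In this section, we prove Proposition~\ref{prop:periodic}. Say that $X,X'\in\Omega$ are \emph{$\delta$-close} on a ball if every point of either set in that ball is within $\delta$ of the other set. We always take $4\delta<\min(r,\varepsilon_0)$. Let $\Phi$ send each point of $X$ in the ball to the nearest point of $X'$. If $x$ is at least $2r$ from the boundary, then Lemma~\ref{lem:contact} shows that $\Phi$ maps the neighbors of $x$ bijectively onto those of $\Phi(x)$. In terms of the graph Laplacian $\triangle w(x)=\sum_{y\sim x}(w(y)-w(x))$, this gives
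\begin{equation} \label{eqn:harmonic}
\triangle\Phi(x)=0,\qquad|\Phi(y)-\Phi(x)|=|y-x|\quad\text{for } y\sim x .
\end{equation}
Affine maps are also harmonic, by (\ref{eqn:balance}). For a ball $B(p,s)$ on which $\Phi$ is defined, put
\[
\dev(p,s)=\min_g\Bigl(s^{-D}\sum_{x\in X\cap B(p,s)}|\Phi(x)-gx|^2\Bigr)^{1/2},
\]
where $g$ runs over the isometries of $\R^D$. By the uniform distribution in Lemma~\ref{lem:exist}, there is $s_0$ such that, for all $s\geq s_0$, all $X\in\Omega$, and all affine maps $T$,
\begin{equation} \label{eqn:affine}
|Tx|\leq C\Bigl(1+\frac{|x-p|}s\Bigr)\Bigl(s^{-D}\sum_{y\in X\cap B(p,s/2)}|Ty|^2\Bigr)^{1/2}.
\end{equation}

\begin{lemma} \label{lem:improve}
Let $\theta>0$. If $s$ is large enough, $\delta$ is small enough, and $X,X'\in\Omega$ are $\delta$-close on $B(p,4s)$, then $\dev(p,s)\leq\theta\dev(p,4s)$.
\end{lemma}

\begin{proof}
Otherwise there are $X_n,X_n'$ that are $\delta_n$-close on $B_{R_n}$, with $\delta_n\to0$, $R_n\to\infty$, and $\dev(0,R_n/4)>\theta d_n$, where $d_n=\dev(0,R_n)$. Then $0<d_n=O(\delta_n)$. Let $g_n$ attain the minimum in $d_n$. By (\ref{eqn:affine}), $g_nx-x=O(\delta_n)$ on $B_{R_n}$. Put $v_n(x)=(g_n^{-1}\Phi_n(x)-x)/d_n$ on that ball, so that $\|v_n\|_n=1$ and $d_nv_n=O(\delta_n)$. Away from the boundary, (\ref{eqn:harmonic}) gives $\triangle v_n=0$ and
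\begin{equation} \label{eqn:strain}
|\langle v_n(y)-v_n(x),y-x\rangle|=\tfrac12d_n|v_n(y)-v_n(x)|^2\leq C\delta_n|v_n(y)-v_n(x)|
\end{equation}
for $x\sim y$. Pass to a subsequence as in Lemma~\ref{lem:perfect}, along which $v_nm_n\to v\,dp$ for some $v\in L^2(B_1)$.

For any $w$ and any finitely supported scalar $\eta$, we have the identity
\begin{equation} \label{eqn:caccioppoli}
\sum_{x\sim y}|\eta w(x)-\eta w(y)|^2=\sum_{x\sim y}(\eta(x)-\eta(y))^2\langle w(x),w(y)\rangle-2\sum_x\eta(x)^2\langle w(x),\triangle w(x)\rangle .
\end{equation}
Let $\eta$ be a smooth cutoff in the open unit ball of the rescaled space. Taking $w=v_n$ shows that $\mathcal E_n(\eta v_n)$ is bounded. So $\eta v_n$ converges strongly to $\eta v$, in the sense of Lemma~\ref{lem:compact}.

For a smooth function $\chi$ on the rescaled space, Taylor's formula and (\ref{eqn:balance}) give
\begin{equation} \label{eqn:taylor}
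R_n^2\,\triangle\chi(x)=\frac12\sum_{y\sim x}\langle\nabla^2\chi(x/R_n)(y-x),y-x\rangle+O(1/R_n).
\end{equation}
If $\chi$ is supported in the open unit ball, then $\sum v_n\triangle\chi=0$. Strong convergence and Lemma~\ref{lem:perfect}(a) let us pass to the limit and conclude that $\int v\,\tr\nabla^2\chi=0$. So $v$ is harmonic, and in particular smooth.

Now $w_n=v_n-v$ tends to 0 in $\|\cdot\|_n$ on compact subsets of the open ball, and $R_n^2\triangle w_n$ is bounded there by (\ref{eqn:taylor}). Hence $\mathcal E_n(\eta w_n)\to0$ by (\ref{eqn:caccioppoli}). That is, $R_n(v_n(y)-v_n(x))-\nabla v(x/R_n)(y-x)$ tends to 0 in mean square over contacts. With (\ref{eqn:strain}), this shows that $\langle\nabla v(p)u,u\rangle=0$ almost everywhere for $dp\,d\sigma_p(u)$. By Lemma~\ref{lem:perfect}(b), $\nabla v$ is skew-symmetric, so $v(p)=b+Tp$ with $T$ skew-symmetric.

The isometry $g_n'x=\exp(d_nT/R_n)x+d_nb$ equals $x+d_nv(x/R_n)+o(d_n)$ on $B_{R_n}$. Using $g_ng_n'$ as a competitor gives $\dev(0,R_n/4)=o(d_n)$, a contradiction.
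\end{proof}

\begin{lemma} \label{lem:exponential}
There is $\delta>0$ with the following property. If $X,X'\in\Omega$ are $\delta$-close on $B_R$, then for some isometry $g$,
\[
|\Phi(x)-gx|\leq Ce^{-c(R-|x|)}\qquad\text{for all } x\in X\cap B_R .
\]
\end{lemma}

\begin{proof}
Let $s\geq s_0$, and let $g_p$ attain the minimum in $\dev(p,s)$. If $|p-p'|\leq s/2$, then (\ref{eqn:affine}) gives
\begin{equation} \label{eqn:chain}
|g_px-g_{p'}x|\leq C(1+|x-p|/s)\bigl(\dev(p,s)+\dev(p',s)\bigr).
\end{equation}
Covering $B(p,4s)$ by a bounded number of balls of radius $s$, we deduce that $\dev(p,4s)\leq C_0\max_{|p'-p|\leq4s}\dev(p',s)$, with $C_0$ independent of $s$. Fix $s$ and $\delta$ as in Lemma~\ref{lem:improve} for $\theta=1/(2C_0)$. Then
\[
\dev(p,s)\leq\tfrac12\max_{|p'-p|\leq4s}\dev(p',s)\qquad\text{for }|p|\leq R-5s .
\]
Since $\dev=O(\delta)$, iteration gives $\dev(p,s)\leq Ce^{-c(R-|p|)}$ for $|p|\leq R-s$. Given $x$, sum (\ref{eqn:chain}) in steps of length $s/2$ along the segment from 0 toward $x$, stopping at a point $p$ with $|p|\leq R-s$ and $|x-p|\leq s$. As $|\Phi(x)-g_px|\leq s^{D/2}\dev(p,s)$, the claim follows with $g=g_0$.
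\end{proof}

\begin{lemma} \label{lem:halfspace}
Let $X,X'\in\Omega$. Suppose that every point $x$ of either set with $x_1<-C$ is within $Ce^{cx_1}$ of the other set. Then $X=X'$.
\end{lemma}

\begin{proof}
First, $\widehat f$ is positive at arbitrarily large radii. If not, $f$ restricted to a line is entire of exponential type, and has $O(R)$ zeros in $[0,R]$. But a measurable subset of $\R^D$ with positive upper density realizes all sufficiently large distances \cite{FKW,B}. Applied to small neighborhoods of $X$, this shows that the gaps between the zeros of $f$ tend to 0, a contradiction.

Let $T=\delta_X-\delta_{X'}$, so that $f*T=0$. By Wiener's lemma, a Schwartz function whose transform has compact support in $\{\widehat f>0\}$ is the convolution of $f$ with an integrable function. It therefore annihilates $T$ under convolution. Write $x=(x_1,x')$, and fix $\xi'\in\R^{D-1}$. There are an interval $I$ and a neighborhood $N$ of $\xi'$ such that $\widehat f>0$ on $I\times N$. Take $\beta\in C_c^\infty(\R)$ and $\chi$ with $\widehat\chi\in C_c^\infty(N)$, and set
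\[
U(s)=\int\beta(s-x_1)\chi(-x')\,dT(x).
\]
Then $U$ is bounded, and $\widehat U$ vanishes on $I$. Pairing nearby points of $X$ and $X'$ shows that $U(s)=O(e^{cs})$ as $s\to-\infty$. So $\widehat U$ is the distributional boundary value of a function holomorphic in a strip below the real axis. Since it vanishes on an interval, $U=0$. By a partition of unity, this holds for all $\chi$ with $\widehat\chi\in C_c^\infty$, and hence $T=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
Existence is in Lemma~\ref{lem:exist}. Let $\Omega_0$ be the compact space of tight sets containing 0, and take $\delta$ from Lemma~\ref{lem:exponential}. For $X,X'\in\Omega_0$, let $R(X,X')$ be the supremum of the $R$ for which $X$ and $gX'$ are $\delta$-close on $B_R$ for some $g\in O(D)$. Since $\Phi(0)=0$, the isometry in Lemma~\ref{lem:exponential} can be taken in $O(D)$. In particular, if $R(X,X')=\infty$, then $X'$ is an orthogonal image of $X$, by compactness of $O(D)$.

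We claim that the finite values of $R(X,X')$ are bounded. Suppose instead that $R(X_n,X_n')=R_n+1\to\infty$. Replacing $X_n'$ by an orthogonal image, we can assume that corresponding points in $B_{R_n}$ differ by at most $Ce^{-c(R_n-|x|)}$. The two sets are not $\delta$-close on $B_{R_n+2}$, so one of them has a point $p_n$ in that ball at distance more than $\delta$ from the other. The exponential estimate forces $|p_n|\geq R_n-C$. Rotate both sets so that $p_n$ lies on the positive $x_1$-axis, translate $p_n$ to the origin, and pass to a limit. We obtain two different tight sets satisfying the hypothesis of Lemma~\ref{lem:halfspace}. This proves the claim.

By compactness, $\Omega_0$ now consists of finitely many $O(D)$-orbits. Apply this to the sets $X-x$ with $x\in X$. The symmetry group of $X$ has finitely many orbits on $X$, so it is discrete and cocompact. By Bieberbach's theorem, $X$ is periodic under a lattice $P$.

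The finite contact graph on $X/P$ is connected. Indeed, let $X_1$ be a $P$-invariant union of components, with $\rho$ points per unit volume. Lemma~\ref{lem:compact}, applied to a smooth cutoff times the indicator of $X_1$, gives $\rho=\rho^2$. Translate $X$ so that $0\in X$. Then (\ref{eqn:balance}) is a linear system for representatives of the other classes in $X/P$. Its right side lies in $P$, and its matrix is the reduced Laplacian of a connected graph, which is invertible over $\Q$ (compare \cite{KS}). Thus $X\subset\Q P$. Finally, Lemma~\ref{lem:perfect}(a) says that the sum of $u\otimes u$ over the contact vectors modulo $P$ is a positive multiple of $I$. In a basis of $P$, this equates a rational matrix with a multiple of the inverse Gram matrix.
\end{proof}

\section{Distances in a periodic packing} \label{sec:distances}

In this section, $X$ is any discrete periodic set with $0\in X\subset\Q P$, where the period lattice $P$ has a rational Gram matrix. Let $L$ be the lattice generated by $X$. Then $\phi$ is supported in $L$ and $P$-periodic, and $\psi$ is supported in $P^*$ and $L^*$-periodic. Both are nonnegative, and they are positive at 0. Up to positive constants, they are each other's Fourier transforms on the dual groups $L/P$ and $P^*/L^*$.

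\begin{proposition} \label{prop:gaps}
After scaling $X$, there are periodic discrete sets $Z,Z'\subset\R$, with all gaps at most $2$, such that every large element of $Z$ is a value $|v|^2$ with $\phi(v)>0$, and every large element of $Z'$ is a value $|\xi|^2$ with $\psi(\xi)>0$. Unless the scaled set is an even unimodular lattice, we can arrange that $Z$ or $Z'$ has a gap less than $2$.
\end{proposition}

We use the following form of Tartakowsky's theorem. A subscript $p$ denotes completion at the prime $p$.

\begin{theorem}[{\cite[Theorem 4.9]{CO}}] \label{thm:local-global}
Let $P$ be a lattice in a positive definite rational quadratic space $V$ of dimension at least $5$, and let $v\in V$. Every sufficiently large rational number represented by $v+P_p$ for all primes $p$ is represented by $v+P$.
\end{theorem}

\begin{lemma} \label{lem:gap}
If $w:\Z\to[0,\infty)$ is nonzero and is a finite sum of functions with integer periods at most $N$, then the gaps in its support are at most $N$.
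\end{lemma}

\begin{proof}
Let $b(x)=\cos^2(\pi x/N)/(N^2-4x^2)$. Then $\widehat b(y)=0$ for $y=0$ and for $|y|\geq1/N$. Every frequency of $w$ is of one of these two kinds, so $\sum_nw(n)b(n-x)=0$ for all $x$. If there were a gap longer than $N$, then a generic $x$ near its midpoint would have $b(n-x)<0$ for every $n$ in the support.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gaps}]
Let $V=\Q P$. Choose an even lattice $\Lambda$ in $V$ such that every $\Lambda_p$ has an orthogonal summand $\Z_p^2$ with $|(a,b)|^2=2ab$. Any even lattice has this property at almost all primes. It can be modified at the others, since $V_p$ is isotropic when $D\geq5$. Let $S$ be a nonempty finite set of primes outside which $P_p=L_p=\Lambda_p=\Lambda_p^*$. Extending by zero, we view $\phi$ and $\psi$ as locally constant, compactly supported functions on $W=\prod_{p\in S}V_p$. Up to positive constants, they are Fourier transforms of each other on $W$.

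For $v\in W$, let $\|v\|_p$ be the infimum of the $p^j$ with $p^jv_p\in\Lambda_p^*$, and define the height $h(v)=\prod_{p\in S}\|v\|_p$. Let $H$ and $H'$ be the maximal heights on the supports of $\phi$ and $\psi$. We will construct $Z$ with gaps at most $2H'/H$. The same argument with $\phi$ and $\psi$ exchanged gives $Z'$ with gaps at most $2H/H'$, and a final scaling makes both bounds equal to 2.

If $t>0$ is a product of integer powers of primes in $S$, then $h(tv)=h(v)/t$. We may therefore scale $X$ by $H$, after which the maximal heights are 1 and $N=HH'$. There is now a vector $v_0\in L$ with $\phi(v_0)>0$ and $\|v_0\|_p=1$ for all $p\in S$, and we want gaps at most $2N$. Put
\[
U=\prod_{p\in S}U_p,\qquad U_p=\{v\in v_0+\Lambda_p:\|v\|_p=1\}.
\]

Let $\tau_p$ be translation of the $p$-component by the vector $p^{-1}(1,0)$ in the summand $\Z_p^2$. A nonempty product of distinct $\tau_p$ moves $U$ to vectors of height greater than 1, where $\phi$ vanishes. Hence $\phi=\prod_{p\in S}(1-\tau_p)\phi$ on $U$. The operator $1-\tau_p$ annihilates the character $\chi_\xi$ of $W$ indexed by $\xi$ whenever $\|\xi\|_p<1$. So, on $U$, the function $\phi$ is a finite linear combination of characters $\chi_\xi$ with
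\begin{equation} \label{eqn:characters}
\|\xi\|_p\geq1\ \text{ for all } p\in S,\qquad h(\xi)\leq N .
\end{equation}
In particular, these heights are positive integers.

Next we push forward under $q(v)=(|v|^2-|v_0|^2)/2$, which maps $U_p$ into $\Z_p$. For $v\in U_p$, $\lambda\in\Lambda_p$, and $j\geq1$,
\[
q(v+p^j\lambda)=q(v)+p^j\bigl(\langle v,\lambda\rangle+p^j|\lambda|^2/2\bigr).
\]
The linear form $\langle v,\cdot\rangle$ maps $\Lambda_p$ onto $\Z_p$, because $v$ is primitive in $\Lambda_p^*$. By Hensel's lemma, $q$ sends Haar measure on $v+p^j\Lambda_p$ to a uniform measure on $q(v)+p^j\Z_p$. Thus the image of Haar measure on $U_p$ has a density $\nu_p$ that is periodic modulo $p$. This density is positive everywhere, as one sees from the vectors whose component in $\Z_p^2$ is $(1,b)$.

Let $\nu_{p,\xi}$ be the density obtained after multiplying Haar measure on $U_p$ by the $p$-component of $\chi_\xi$. If $\|\xi\|_p=p^j$ with $j\geq1$, then $\nu_{p,\xi}$ is periodic modulo $p^j$. If $\|\xi\|_p=1$, it is a constant multiple of $\nu_p$. In either case, $\nu_{p,\xi}/\nu_p$ has period $\|\xi\|_p$.

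Now let $w$ be the density of the image of $\phi\,dv$ on $U$, divided by $\prod_{p}\nu_p$. This is a nonnegative, nonzero, locally constant function on $\prod_{p\in S}\Z_p$. By (\ref{eqn:characters}), its restriction to $\Z$ is a sum of functions with periods at most $N$. Lemma~\ref{lem:gap} shows that
\[
Z=\{|v_0|^2+2n: n\in\Z,\ w(n)>0\}
\]
has gaps at most $2N$. Each element of $Z$ is represented, at all primes in $S$, by one of the finitely many cosets of $P$ in $\supp\phi$. At a prime outside $S$ this coset is $\Lambda_p$, which represents all of $2\Z_p$. So Theorem~\ref{thm:local-global} applies, and the first assertion is proved.

For the second, scale so that both gap bounds are 2, and suppose that all gaps of $Z$ and $Z'$ equal 2. If $v\neq0$ and $\phi(v)>0$, then $v+P_p$ represents a neighborhood of $|v|^2$ for each $p$. By Theorem~\ref{thm:local-global}, $v+P$ represents all large terms of some arithmetic progression through $|v|^2$, whose difference is commensurable with the period of $Z$. If $|v|^2\notin Z$, adding this progression to $Z$ creates a gap less than 2. The same applies to $\psi$ and $Z'$.

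In the remaining case, the squared lengths of the nonzero vectors in $\supp\phi$ lie in one class modulo 2. They include $|v|^2$, $4|v|^2$, and $9|v|^2$ for $0\neq v\in P$, so that class is $2\Z$. Likewise all squared lengths in $\supp\psi$ are even. Then $L$ is even, and so is $L^*\subset\supp\psi$. Hence $L=L^*$. If $\psi(\xi)>0$, then all vectors in $\xi+L$ have even squared length, which forces $\xi\in L^*$. So $\delta_X$ is $L$-periodic, and $X=L$.
\end{proof}

\section{Double zeros} \label{sec:zeros}

In this section, we show that the zeros in dimensions 8 and 24 are as dense as double zeros can be. No sign conditions are needed, and we reuse the letters $f,F,G$ for a general radial function.

\begin{proposition} \label{prop:unique}
Let $f(x)=F(|x|^2)$ be real and continuous, with $\widehat f(\xi)=G(|\xi|^2)$ and $\int(1+|x|^2)(|f|+|\widehat f|)<\infty$. Let $Z,Z'\subset\R$ be periodic discrete sets with all gaps at most $2$. Suppose that $F=F'=0$ at all large points of $Z$, and $G=G'=0$ at all large points of $Z'$.
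\begin{enumerate}
\item[(a)] With $m=\lfloor(D-1)/2\rfloor$, we have $\int|x|^{2m+4}(|f|^2+|\widehat f|^2)<\infty$.
\item[(b)] If $Z$ or $Z'$ has a gap less than $2$, then $f=0$.
\end{enumerate}
\end{proposition}

\begin{lemma} \label{lem:wirtinger}
Let $E\subset\R$ be discrete and meet every closed interval of length $2$. If $u\in C_c^3(\R)$ and $u=u'=0$ on $E$, then $\|u'''\|_2^2\geq\pi^4\|u'\|_2^2$. If, in addition, every interval of length $l$ contains two points of $E$ at a distance in $[\varepsilon,2-\varepsilon]$, then $\pi^4$ can be replaced by a larger constant depending only on $l$ and $\varepsilon$.
\end{lemma}

\begin{proof}
Between consecutive points of $E$, the function $u'$ has mean zero and equal boundary values. Wirtinger's inequality for periodic functions gives $\|u''\|_2\geq\pi\|u'\|_2$. With $b=u'''+\pi^2u'$, integration by parts then gives
\[
\|u'''\|_2^2-\pi^4\|u'\|_2^2=\|b\|_2^2+2\pi^2\bigl(\|u''\|_2^2-\pi^2\|u'\|_2^2\bigr)\geq\|b\|_2^2 .
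\]
Let $I$ be an interval of length $l$ containing two points $z,z'$ as in the hypothesis. By variation of constants, $u(t)=\lambda(1-\cos\pi(t-z))+O(\|b\|_{L^2(I)})$ in $C^1(I)$ for some $\lambda$. Evaluating at $z'$ shows that $\lambda=O(\|b\|_{L^2(I)})$. Hence $\|u'\|_{L^2(I)}\leq C\|b\|_{L^2(I)}$, and we sum over a partition of $\R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}(a)]
By (\ref{eqn:bessel}) and the second moment of $\widehat f$, the radial derivative of $f$ of order $m+2$ is $O(|x|^{-m})$. There are $m+2$ zero radii within $O(1/|x|)$ of any large radius $|x|$. Rolle's theorem gives $f(x)=O(|x|^{-2m-2})$, and we multiply this by $\int|x|^2|f|<\infty$. The same argument applies to $\widehat f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}(b)]
Suppose that $Z$ has a gap less than 2. We first prove Gaussian decay. Put $f_v(x)=f(x)e^{-\pi|x-v|^2}$ and $V(v,\xi)=\widehat{f_v}(\xi)$. Replacing $f$ by $\widehat f$ changes $|V(v,\xi)|$ to $|V(-\xi,v)|$. The two marginals of $|V|^2$ are the convolutions of $|f|^2$ and $|\widehat f|^2$ with a Gaussian. Since $m\geq2$, part (a) shows that $|V|^2$ has finite moments up to order 8, and that $f\in H^4(\R^D)$.

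Fix $0<\eta\leq1/2$, let $|v|$ be large, and let $\partial$ be the derivative in the direction of $v$. Multiply $f_v$ by a smooth cutoff that is supported in $B(v,\eta|v|)$ and equals 1 on $B(v,\eta|v|/2)$. The result $u_v$ differs from $f_v$ by $O(e^{-c|v|^2})$ in $H^3$. On a line parallel to $v$, with arc length $s$, we have
\[
2(1-\eta)|v|\leq\partial|x|^2\leq2(1+\eta)|v|
\]
within the support. So, as a function of $2(1-\eta)|v|s$, the restriction of $u_v$ satisfies both hypotheses of Lemma~\ref{lem:wirtinger}, with $l$ and $\varepsilon$ independent of $\eta$ and $v$. (Outside the support, we add points to $E$ freely.) Integrating over all such lines gives
\[
\|\partial^3u_v\|_2^2\geq(2\pi a|v|)^4\|\partial u_v\|_2^2,\qquad a=(1+c_0)(1-\eta),
\]
where $c_0>0$ does not depend on $\eta$. By Plancherel's formula and $|\langle\xi,v\rangle|\leq|\xi||v|$,
\begin{equation} \label{eqn:local}
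\int\bigl(|\xi|^4-a^4|v|^4\bigr)\langle\xi,v\rangle^2|V(v,\xi)|^2d\xi\geq-Ce^{-c|v|^2}.
\end{equation}
Applied to $\widehat f$, the first part of Lemma~\ref{lem:wirtinger} gives the same inequality with the roles of $v$ and $\xi$ exchanged, and with $b=1-\eta$ in place of $a$. Choose $\eta$ so that $ab>1$.

Let $d\mu=\langle\xi,v\rangle^2|V|^2dv\,d\xi$, and consider the finite, nonincreasing functions
\[
\alpha(T)=\int(|v|^4-T)_+\,d\mu,\qquad\beta(T)=\int(|\xi|^4-T)_+\,d\mu .
\]
For large $T$, integrate (\ref{eqn:local}) over $a^4|v|^4>T$ and use $(|\xi|^4-T)_+\geq|\xi|^4-T$. With the symmetric inequality, this gives
\[
\beta(T)\geq a^4\alpha(T/a^4)-Ce^{-c\sqrt T},\qquad\alpha(T)\geq b^4\beta(T/b^4)-Ce^{-c\sqrt T}.
\]
Hence $\alpha(T)\geq(ab)^4\alpha(T)-Ce^{-c\sqrt T}$, so $\alpha(T)=O(e^{-c\sqrt T})$. Therefore $\int e^{c|v|^2}d\mu<\infty$ for some $c>0$. Poincar\'e's inequality $\|u_v\|_2\leq C|v|\,\|\partial u_v\|_2$ now yields $\int e^{c|v|^2}\|f_v\|_2^2\,dv<\infty$, and thus $\int e^{c|x|^2}|f|^2<\infty$. The same reasoning applies to $\beta$ and $\widehat f$.

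It remains to improve the rate. Suppose $\int e^{\pi\lambda|x|^2}(|f|+|\widehat f|)<\infty$ with $0<\lambda<1$, which we now know for small $\lambda$. By Fourier inversion, $F$ is entire and
\[
|F(t)|\leq C\exp\bigl(\pi(\Im\sqrt t)^2/\lambda\bigr)=C\exp\bigl(\pi(|t|-\Re t)/(2\lambda)\bigr).
\]
Let $\omega$ be a period of $Z$, and put $\Pi(t)=\prod_{z\in Z/\omega\Z}\sin^2(\pi(t-z)/\omega)$. There are at least $\omega/2$ factors, so $|\Pi(t)|\geq ce^{\pi|\Im t|}$ for $|\Im t|\geq1$. The quotient $F/\Pi$ is holomorphic and of exponential type in a half-plane $\Re t\geq t_0$. On the rays $\arg(t-t_0)=\pm\theta$ with $\tan(\theta/2)=\lambda$, these estimates give
\[
|F(t)/\Pi(t)|\leq C\exp\Bigl(-\frac{\pi\lambda}{1-\lambda^2}\Re t\Bigr).
\]
By the Phragm\'en--Lindel\"of principle, the same bound holds between the rays. So $f$, and likewise $\widehat f$, is $O(\exp(-\pi\lambda'|x|^2))$ with $\lambda'=\lambda/(1-\lambda^2)$. Iterating, we reach a rate greater than 1. Then $f=0$ by Hardy's uncertainty principle.
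\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unimodular}]
Let $X$ be tight and contain 0. Proposition~\ref{prop:periodic} allows us to apply Proposition~\ref{prop:gaps}, and we scale $f$ along with $X$. By (\ref{eqn:slack}), $F$ and $G$ vanish at the large points of $Z$ and $Z'$. These zeros are double because of the sign conditions. The required moments are finite by Lemmas~\ref{lem:optimal} and \ref{lem:contact}. Since $f\neq0$, Proposition~\ref{prop:unique}(b) shows that the scaled set is an even unimodular lattice. Such a lattice has one point per unit volume, as does $X$, so the scale factor is 1.
\end{proof}

\section{Even unimodular lattices} \label{sec:modular}

In this section, we prove Proposition~\ref{prop:824}. Suppose that an even unimodular lattice is tight. Then $k=D/2$ is divisible by 4. Put $\ell=\lfloor k/12\rfloor$. By Lemma~\ref{lem:contact}, $r^2$ is the minimal squared length in the lattice, so the classical bound of \cite{MOS} gives
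\begin{equation} \label{eqn:mos}
r^2\leq2\ell+2 .
\end{equation}

\subsection{Large dimensions}

\begin{lemma} \label{lem:mellin}
We have $D<240$.
\end{lemma}

\begin{proof}
Suppose $D\geq240$, so that $r^2\leq D/12+2\leq11D/120$. The function $\widehat f-f$ is nonzero, since otherwise $f$ and $\widehat f$ would both have compact support. Let $g$ be its positive multiple with $\|g\|_1=1$. Then $\widehat g=-g$, $\int g=0$, $g(x)=O(|x|^2)$ near 0, and $g\geq0$ outside $B_r$. In particular, $\int_{B_r}|g|\geq1/2$.

The Mellin transform $\mathcal M(u)=\int g(x)(|x|/r)^{-2u}dx$ is holomorphic and bounded in the strip $0\leq\Re u\leq k$, with $|\mathcal M(iy)|\leq1$. The formula for the Fourier transform of $|x|^{-2u}$ gives
\[
\mathcal M(u)=-(\pi r^2)^{2u-k}\frac{\Gamma(k-u)}{\Gamma(u)}\mathcal M(k-u).
\]
Hence $|\mathcal M(k+iy)|\leq\prod_{j=0}^{k-1}\pi r^2/|j+iy|$. Put
\[
Q(u)=\Bigl(\frac{2k}{\pi r^2}\Bigr)^u\prod_{j=1}^k\frac{\Gamma\bigl((k+j+u)/2k\bigr)}{\Gamma\bigl((k+j-u)/2k\bigr)} .
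\]
This has polynomial growth in the strip, with $|Q(iy)|=1$ and $|Q(k+iy)|=\prod_{j=1}^k|j+iy|/(\pi r^2)$. So $\frac{k-u}{k+u}\mathcal M(u)Q(u)$ has modulus at most 1 on both edges, and therefore throughout the strip.

We estimate $Q$ on the line $\Re u=\sigma=k/4$. Let $\Psi=\Gamma'/\Gamma$ and $a_j=\frac12+\frac j{2k}$. The logarithm of the modulus of the product in $Q(\sigma+iy)$ is
\[
\sum_{j=1}^k\int_{-1/8}^{1/8}\Re\Psi\Bigl(a_j+s+\frac{iy}{2k}\Bigr)ds .
\]
Comparing the partial fraction series for $\Psi$ with an integral gives $\Re\Psi(a+iY)\geq\Psi(a)+\frac12\log(1+Y^2/a^2)$, and here $a\leq9/8$. Since $\Psi$ is increasing, $\sum_j\Psi(a_j+s)\geq2k\Lambda(s)$, where $\Lambda(s)=\log\bigl(\Gamma(1+s)/\Gamma(\frac12+s)\bigr)$. The function $\Lambda$ is concave, so the reflection formula gives
\[
\int_{-1/8}^{1/8}\Lambda\geq\frac{\Lambda(1/8)+\Lambda(-1/8)}8=\frac18\log\frac{\cot(\pi/8)}8=\frac18\log\frac{1+\sqrt2}8 .
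\]
Altogether,
\[
|\mathcal M(\sigma+iy)|\leq\frac53\,\beta^\sigma\Bigl(1+\frac{16y^2}{81k^2}\Bigr)^{-\sigma/2},\qquad\beta=\frac{8\pi r^2}{(1+\sqrt2)D}<0.955 .
\]
Write $\mathcal M(u)=\int w(v)e^{-uv}dv$, where $v=\log(|x|^2/r^2)$. By Cauchy--Schwarz and Plancherel, and since $\sigma\geq30$,
\[
\Bigl(\int_{B_r}|g|\Bigr)^2=\Bigl(\int_{-\infty}^0|w|\Bigr)^2\leq\frac1{4\pi\sigma}\int|\mathcal M(\sigma+iy)|^2dy\leq\frac{25}8\beta^{2\sigma}<\frac15 .
\]
Here we used $\int(1+Y^2)^{-\sigma}dY\leq\pi/2$. This contradicts $\int_{B_r}|g|\geq1/2$.
\end{proof}

\subsection{The extremal modular form}

We may now assume $\ell\leq9$. Let $M_k$ be the space of modular forms of weight $k$ for $\mathrm{SL}(2,\Z)$. Write $q=e^{2\pi iz}$, let $E_w$ be the Eisenstein series with constant term 1, with $E_0=1$, and let $\Delta$ be the discriminant. There is a unique form $\Theta=1+\sum_{n>\ell}\Theta_nq^n$ in $M_k$. Its coefficients are not all positive for large $k$ \cite{MOS,JR}, but in our range a direct estimate suffices.

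\begin{lemma} \label{lem:positive}
If $4\mid k$ and $\ell\leq9$, then $\Theta_n>0$ for all $n>\ell$.
\end{lemma}

\begin{proof}
The coefficients of $E_k$ for $n\geq1$ satisfy $\gamma n^{k-1}\leq e_n\leq\zeta(k-1)\gamma n^{k-1}$ for some $\gamma>0$. This settles $\ell=0$. For $\ell\geq1$ we have $\zeta(k-1)<1.01$, and we write $\Theta=E_k-\sum_{m=1}^\ell c_mg_m$ with $g_m=\Delta^mE_{k-12m}$.

On the standard fundamental domain, $|q|\leq e^{-\pi\sqrt3}$, so $|\Delta/q|<1.111$. There we also have $|cz+d|^2\geq\max(1,(c^2+d^2)/2)$ for coprime integers $c,d$. So, for $w\geq4$,
\[
|E_w(z)|\leq2\sum_{\gcd(c,d)=1}(c^2+d^2)^{-2}=\frac{8\zeta(2)L(2,\chi_{-4})}{\zeta(4)}<12 .
\]
Thus $|g_m|\leq K|q|^m$ on the fundamental domain, where $K=12(1.111)^\ell$. The invariant function $(\Im z)^{k/2}|g_m(z)|$ is then at most $K(k/4\pi em)^{k/2}$ everywhere. Integrating along $\Im z=k/4\pi n$, we find that the coefficient of $q^n$ in $g_m$ has modulus at most $K(n/m)^{k/2}$.

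Let $U_n=K\sum_{m\leq n}|c_m|m^{-k/2}$. For $n\leq\ell$, the vanishing of the coefficient of $q^n$ in $\Theta$ gives $|c_n|\leq e_n+n^{k/2}U_{n-1}$. Hence
\[
U_n\leq(1+K)U_{n-1}+1.01K\gamma n^{k/2-1}.
\]
Put $\kappa=(\ell/(\ell+1))^{k/2-1}$. Bernoulli's inequality gives $(\ell+1-j)^{k/2-1}\leq(\ell+1)^{k/2-1}\kappa^j$, and so
\[
U_\ell\leq\gamma(\ell+1)^{k/2-1}\cdot1.01K\sum_{j\geq1}(1+K)^{j-1}\kappa^j<\gamma(\ell+1)^{k/2-1},
\]
provided that $(1+2.01K)\kappa<1$. This holds for $\ell=1$, where $K<13.4$ and $\kappa\leq1/32$. It also holds for $2\leq\ell\leq9$, where $K<31$ and $\kappa\leq(2/3)^{11}<1/86$. Finally, $\Theta_n\geq\gamma n^{k-1}-n^{k/2}U_\ell>0$ for $n>\ell$.
\end{proof}

To apply summation formulas to $f$, let $\mathcal H$ be the Hilbert space of radial functions $g$ for which $(1+|x|)^{k+1}g$ and $(1+|x|)^{k+1}\widehat g$ are in $L^2$. Its norm controls $\|x^\alpha\partial^\beta g\|_2$ for $|\alpha|+|\beta|\leq k+1$. By Proposition~\ref{prop:unique}(a), $f\in\mathcal H$. Writing $g(x)=g^\circ(|x|^2)$, we have $|g(0)|\leq C\|g\|_{\mathcal H}$ and
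\begin{align*}
\sum_{n\geq1}n^{k-1}\bigl(|g^\circ(2n)|+|(g^\circ)'(2n)|\bigr)
&\leq C\int_{|x|\geq1}\Bigl(|g|+\frac{|\nabla g|}{|x|}+\frac{|\nabla^2g|}{|x|^2}\Bigr)dx \\
&\leq C\|g\|_{\mathcal H}.
\end{align*}
The Gaussians $g_z(x)=e^{\pi iz|x|^2}$ with $\Im z>0$ span a dense subspace of the radial Schwartz functions \cite[Lemma 2.2]{CKMRV2}, hence of $\mathcal H$. They satisfy $\widehat{g_z}=z^{-k}g_{-1/z}$. So a summation formula with coefficients $O(n^{k-1})$ holds on $\mathcal H$ as soon as it holds for Gaussians. In particular, the modularity of $\Theta$ gives
\[
g(0)+\sum_{n>\ell}\Theta_ng^\circ(2n)=\widehat g(0)+\sum_{n>\ell}\Theta_n(\widehat g)^\circ(2n)\qquad(g\in\mathcal H).
\]
Take $g(x)=f(\lambda x)$ with $\lambda=r/\sqrt{2\ell+2}$, which is at most 1 by (\ref{eqn:mos}). The left side is at most 1 and the right side is at least $\lambda^{-D}$. So $\lambda=1$, and every term in both sums vanishes. By Lemma~\ref{lem:positive}, the sign conditions, and Lemma~\ref{lem:contact}, the function $H=F+G$ satisfies
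\begin{equation} \label{eqn:zeros}
\begin{gathered}
H(2n)=0\quad(n\geq\ell+1),\qquad H'(2n)=0\quad(n\geq\ell+2),\\
H'(2\ell+2)=F'(r^2)<0 .
\end{gathered}
\end{equation}

\subsection{A summation formula with derivatives}

The next lemma contradicts (\ref{eqn:zeros}) unless $k=4$ or 12. This completes the proof of Proposition~\ref{prop:824}, and with it the proof of Theorem~\ref{thm:main}.

\begin{lemma} \label{lem:derivative}
If $4\mid k$ and $k\neq4,12$, then there are coefficients $A_n,B_n$ with $B_{\ell+1}\neq0$ such that
\[
\sum_{n\geq\ell+1}\bigl(3A_nH(2n)+B_nH'(2n)\bigr)=0
\]
whenever $H=(g+\widehat g)^\circ$ with $g\in\mathcal H$.
\end{lemma}

\begin{proof}
For $(a,b,c)\in M_{k+2}\times M_k\times M_{k-2}$, put
\[
B=a+bE_2+cE_2^2=\sum B_nq^n,\qquad A=b+2cE_2=\sum A_nq^n .
\]
With $\lambda=6/(\pi i)$, define
\[
Y_0=B,\qquad Y_1=zB+\tfrac12\lambda A,\qquad Y_2=z^2B+\lambda zA+\lambda^2c .
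\]
The law $E_2(-1/z)=z^2E_2(z)+\lambda z$ gives
\[
Y_0(-1/z)=z^kY_2(z),\qquad Y_1(-1/z)=-z^kY_1(z),\qquad Y_2(-1/z)=z^kY_0(z),
\]
while $z\mapsto z+1$ acts on $(Y_0,Y_1,Y_2)$ by a unipotent matrix. Hence the Wronskian of $Y_0,Y_1,Y_2$ lies in $M_{3k+6}$. It is nonzero if $B\neq0$, since $1,z,z^2$ are linearly independent over periodic functions. (Wronskians are used in a similar way in the theory of extremal quasimodular forms \cite{KK}.)

First let $k=8n$ with $n=1,2,3$. The triples $(a,b,c)$ form a space of dimension $2n+1$, so there is a nonzero triple with $A,B=O(q^n)$. It has $B\neq0$, because $E_2$ is transcendental over modular forms. If $B_n=0$, the Wronskian would vanish at the cusp to order at least $2n+1$. The valence formula allows at most $(3k+6)/12=2n+\frac12$, so $B_n\neq0$. Multiplying these three triples by powers of $\Delta$, we obtain $A,B=O(q^{\ell+1})$ with $B_{\ell+1}\neq0$ in every weight $k\neq4,12$ divisible by 4.

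To bound the coefficients, write $B=\vartheta^2h_1+\vartheta h_2+h_3$, where $\vartheta=q\,d/dq$ and $h_1,h_2,h_3$ are modular of weights $k-2,k,k+2$. This is possible because $\vartheta h-\frac w{12}E_2h$ is modular for $h\in M_w$. Differentiating with respect to $E_2$ gives $A=\frac{k-1}6\vartheta h_1+\frac k{12}h_2$. As $A_0=B_0=0$, both $h_2$ and $h_3$ are cuspforms. Hecke's bounds then give $A_n,B_n=O(n^{k-1})$.

The functional $\mathcal L(g)=\sum_n\bigl(3A_ng^\circ(2n)+B_n(g^\circ)'(2n)\bigr)$ is therefore continuous on $\mathcal H$. On Gaussians,
\[
\mathcal L(g_z)=\pi iY_1(z),\qquad\mathcal L(\widehat{g_z})=\pi iz^{-k}Y_1(-1/z)=-\pi iY_1(z).
\]
So $\mathcal L(g+\widehat g)=0$ for all $g\in\mathcal H$.
\end{proof}

\end{document}
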